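\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{Prop}{Proposition}
\newtheorem{cor}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{oss}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\p}{\partial}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Sing}{Sing}

\begin{document}
\title{\textbf{Non-stationary limits of smooth harmonic maps}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study sequences of smooth harmonic maps with bounded energies from a Euclidean ball of dimension $n\geq3$ into a closed Riemannian manifold. Such a sequence leaves behind a weakly harmonic map $u$ and an $(n-2)$-varifold carried by the blow-up set, and the first variations of the two add up to zero. We answer in the negative the question whether each of them must be stationary. The previously known counterexamples are sequences of singular maps. Our first example is explicit, its target is real analytic, and each map of the sequence minimizes the energy in its homotopy class. It is obtained by calibrating the Dirichlet energy with three closed $2$-forms, as happens for triholomorphic maps; the failure of stationarity is then measured by a period of these forms. With smooth targets we show further that any compact subset of a line in $\R^3$ is a blow-up set. In particular the singular set of a weak limit of smooth harmonic maps can have positive $\Hc^{n-2}$-measure.
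\end{abstract}

\section{Introduction}

Sequences of smooth harmonic maps with bounded energies arise when one compactifies a space of solutions, runs a continuity method, or looks at an entire solution from far away. On a surface their limits are again harmonic maps, together with finitely many harmonic spheres. In higher dimensions energy can escape along a set of codimension two, and it is a basic problem to decide how much of the variational structure survives.

Let $(\Nc,h)$ be a closed Riemannian manifold and let $B^n\subset\R^n$ be the unit ball. For a symmetric $2$-tensor $\gamma$ on $B^n$ we put
\[
S(\gamma)=\tfrac12(\tr\gamma)I-\gamma .
\]
The \textit{stress-energy tensor} of $u\in W^{1,2}(B^n,\Nc)$ is $S_u=S(u^*h)$. If $u$ is smooth, with tension field $\tau(u)$, then \cite{BE}
\begin{equation}\label{eq:BE}
\dv S_u=-h(\tau(u),du).
\end{equation}
A weakly harmonic map is \textit{stationary} when $\dv S_u=0$ as a distribution. By the theorems of L.~C.~Evans \cite{Evans} and F.~Bethuel \cite{Beth}, the singular set of a stationary map satisfies $\Hc^{n-2}(\Sing u)=0$.

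Take now smooth harmonic maps $u_\ell:B^n\to\Nc$ with bounded energies. R.~Schoen \cite{Schoen} showed that a subsequence converges weakly to a weakly harmonic map $u$, and smoothly outside a closed set $\Sigma$ of locally finite $\Hc^{n-2}$-measure, the \textit{blow-up set}. F.-H.~Lin \cite{Lin} proved that $\Sigma$ is rectifiable and that
\[
\tfrac12|du_\ell|^2dx\rightharpoonup\tfrac12|du|^2dx+\Theta\,\Hc^{n-2}|_\Sigma .
\]
The density $\Theta$ is almost everywhere a sum of energies of harmonic spheres (Lin--Rivi\`ere \cite{LR} for spherical targets, Naber--Valtorta \cite{NV} in general). The blow-up formula of J.~Li and G.~Tian \cite{LiTian} says that
\begin{equation}\label{eq:LiTian}
\int_{B^n}S_u:\nabla Y+\int_\Sigma\Theta\,\dv_\Sigma Y\,d\Hc^{n-2}=0\qquad\text{for all }Y\in C^\infty_c(B^n,\R^n).
\end{equation}
The following question has accompanied the theory since \cite{LiTian} and \cite{Lin}.

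\medskip
\textbf{Question}: Do the two terms in (\ref{eq:LiTian}) vanish separately? Equivalently, is the weak limit $u$ stationary, and is $(\Sigma,\Theta)$ a stationary varifold?
\medskip

A positive answer would give partial regularity for $u$ and would make $\Sigma$ a generalized minimal submanifold. If the $u_\ell$ are merely stationary the answer is negative, by an example of W.~Ding, J.~Li and W.~Li \cite{DLL}. Recently S.~Li and Z.~Wang \cite{LW} found a stationary map with a non-stationary tangent map. In both works the maps of the sequence are already singular. For smooth maps the question has, to the best of our knowledge, remained open. We settle it as follows; throughout, $e=(0,0,1)$.

\begin{thm}\label{thm:analytic}
There exist a closed real analytic Riemannian $5$-manifold $(\Nc,h)$ and a real analytic harmonic map $U:\R^3\to\Nc$ such that the maps $u_\ell(x)=U(\ell x)$ have bounded energies on $B^3$ and:
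\begin{description}
\item[(i)] on every ball, $u_\ell$ minimizes the energy among the smooth maps that are homotopic to it relative to the boundary;
\item[(ii)] $u_\ell$ converges weakly to a $0$-homogeneous map $u$, smooth outside the origin; $\Sigma$ is the $x_3$-axis, with $\Theta=\frac{7\pi}6$ for $x_3>0$ and $\Theta=\frac{5\pi}6$ for $x_3<0$;
\item[(iii)] $\dv S_u=-\frac\pi3\,e\,\delta_0$.
\end{description}
In particular neither $u$ nor the varifold $(\Sigma,\Theta)$ is stationary.
\end{thm}

The idea comes from the work of C.~Bellettini and G.~Tian \cite{BT} on triholomorphic maps. The energy of such a map is a null Lagrangian built from three closed $2$-forms on the target (see also \cite{ChenLi}). It is pointed out in \cite{BT} that stationarity depends on the closedness of the pull-backs of these forms, and that this property need not survive a weak limit. A homological argument and a calibration argument are then used to show that the bubbles at two points of a regular piece of $\Sigma$ have the same class and the same energy, \textit{provided that $u$ is smooth near that piece}. We run this reasoning backwards. We keep the three closed forms, drop the hyperK\"ahler structure, and build a target in which two calibrated bubbles of different energies differ in homology by the link of a calibrated cone. The map $U$ is a homology between these three spheres.

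\medskip

In Theorem \ref{thm:analytic} the limit has only one singular point. Our second result shows that, for smooth targets, the expected consequences of stationarity fail too.

\begin{thm}\label{thm:cantor}
Let $K\subset(-1,1)$ be a non-empty compact set, regarded as a subset of the $x_3$-axis. There exist a smooth metric on $\Nc=\mathbb T^3\times S^2\times S^1$ and smooth harmonic maps $u_\ell:B^3\to\Nc$ with bounded energies such that $\Sigma=K$, the density $\Theta$ is a positive constant, and the singular set of the weak limit $u$ is the boundary of $K$ in $\R$.
\end{thm}

If $K$ is a Cantor set of positive length, the blow-up set is totally disconnected and $\Hc^1(\Sing u)>0$. So the Evans--Bethuel estimate does not extend to weak limits of smooth harmonic maps.

\begin{oss}
Composing with the projection $\R^n\to\R^3$ gives examples in every dimension $n\geq3$, with $\Sigma$ and $\Sing u$ multiplied by $\R^{n-3}$. Property (i) persists, by applying it on each three-dimensional slice.
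\end{oss}

\begin{oss}
Choosing the metric to suit a given map or submanifold is a well-known method; see B.~White \cite{White} and L.~Simon \cite{Simon}. W.~Jiang, C.~Li and W.~Yu \cite{JLY} constructed stationary harmonic maps with prescribed singular sets of dimension $n-2$, necessarily of measure zero. When $\Hc^1(K)=0$ the limit in Theorem \ref{thm:cantor} is a map of this kind. What is new here is the smooth approximating sequence and the case $\Hc^1(K)>0$. The picture of a bubble whose size drops to zero along an axis goes back to Hardt--Lin--Poon \cite{HLP}, and the term that we use to control this size is the interaction found by Brezis--Coron \cite{BC}.
\end{oss}

\begin{oss}
Our targets are built for the purpose. We do not decide the Question for round spheres, nor for triholomorphic maps into hyperK\"ahler manifolds. We do not claim that the maps in Theorem \ref{thm:cantor} are minimizing, and we do not know whether $\Hc^{n-2}(\Sing u)>0$ can occur with an analytic target.
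\end{oss}

\textbf{Notation}. We write $x=(w,z)\in\C\times\R$ and $\jb{y}=(1+|y|^2)^{1/2}$. A dot denotes the Euclidean product, also in $\C=\R^2$. The indices $a,b\in\{1,2,3\}$ are read modulo $3$. We fix a smooth $\chi:\R\to[0,1]$ equal to $1$ on $(-\infty,2]$ and to $0$ on $[3,\infty)$. In dimension three the map $\gamma\mapsto S=S(\gamma)$ is invertible:
\begin{equation}\label{eq:inverse}
\tr S=\tfrac12\tr\gamma,\qquad\gamma=(\tr S)I-S .
\end{equation}

\section{Dirichlet energy and triples of closed forms}
\label{sec:triples}

Let $h$ be a symmetric $2$-tensor and $\om=(\om_1,\om_2,\om_3)$ a triple of $2$-forms on a manifold. For a linear map $A$ from $\R^3$ into a tangent space, with columns $A_1,A_2,A_3$, set
\[
D_{h,\om}(A)=\frac12\sum_ah(A_a,A_a)-\sum_a\om_a(A_{a+1},A_{a+2}).
\]
This is linear in the pair $(h,\om)$. We call a continuous form \textit{closed} if it is a locally uniform limit of smooth closed forms. A triple of closed forms on $(\Nc,h)$ is \textit{calibrating} if $D_{h,\om}\geq0$, and a map $u$ is then \textit{calibrated} if $D_{h,\om}(du)=0$.\footnote{Up to sign, the K\"ahler forms of a hyperK\"ahler manifold are a calibrating triple. The calibrated maps are then the triholomorphic maps on $\R^4$ that do not depend on one of the variables.}

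\begin{Prop}\label{Prop:calibrated}
A smooth calibrated map $u:\R^3\to\Nc$ minimizes the energy on every ball in its homotopy class relative to the boundary, and is therefore harmonic. Moreover
\begin{equation}\label{eq:rows}
u^*\om_a=\sum_b(S_u)_{ab}\,dx_{b+1}\wedge dx_{b+2}.
\end{equation}
\end{Prop}

\begin{proof}
For any smooth $v$ on a ball $B$ we have
\[
\frac12\int_B|dv|^2=\int_BD_{h,\om}(dv)+\sum_a\int_Bdx_a\wedge v^*\om_a .
\]
The last sum is invariant under homotopies fixing $\p B$. For smooth closed forms this is Stokes' theorem, and it passes to uniform limits. This gives the first statement.

The function $L\mapsto D_{h,\om}(du\circ L)$ on $3\times3$ matrices has a minimum at the identity. Write $A=du$ and $\gamma=u^*h$. Varying $A_1$ in the direction $A_2$ gives $\om_2(A_2,A_3)=-\gamma_{12}$. Varying $A_1$ in the direction $A_1$, and using $D_{h,\om}(A)=0$, gives $\om_1(A_2,A_3)=\frac12\tr\gamma-\gamma_{11}$. The other entries of (\ref{eq:rows}) are obtained in the same way.
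\end{proof}

Identity (\ref{eq:rows}) is pointwise. It shows that the flux of $S_u$ around a singular point of a calibrated map is the vector of periods of $\om$. It also tells us how to look for the forms when the stress-energy tensor is given.\footnote{Null Lagrangians were used to prove minimality of harmonic diffeomorphisms by Coron--H\'elein \cite{CH} and, in dimension three, by H\'elein \cite{Helein}.} For a field $T$ of symmetric matrices on $\R^3$, with coordinates $X$, put
\[
h^T=(\tr T)|dX|^2-T(dX,dX),\qquad\om^T_a=\sum_bT_{ab}\,dX_{b+1}\wedge dX_{b+2}.
\]
Then $d\om^T_a=(\dv T)_a\,dX_1\wedge dX_2\wedge dX_3$.

\begin{lem}\label{lem:algebra}
We have $D_{h^T,\om^T}(I)=0$. If $T\geq\mu I$ with $\mu\geq0$, then
\[
D_{h^T,\om^T}(A)\geq\frac\mu2\left(dX_3(A_1)^2+dX_3(A_2)^2\right).
\]
\end{lem}

\begin{proof}
The first claim is $\frac12\tr h^T=\tr T$. Write $A_{ab}=dX_a(A_b)$. For $T=e\otimes e$,
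\begin{equation}\label{eq:Wirtinger}
2D_{h^T,\om^T}(A)=(A_{11}-A_{22})^2+(A_{12}+A_{21})^2+A_{13}^2+A_{23}^2 .
\end{equation}
Rotating domain and target together, and using linearity in $T$, we get $D_{h^T,\om^T}\geq0$ whenever $T\geq0$. For $T=I$ we add the three cyclic permutations of (\ref{eq:Wirtinger}); the sum contains $A_{31}^2+A_{32}^2$. Now write $T=\mu I+(T-\mu I)$.
\end{proof}

\section{Construction of a calibrating triple}
\label{sec:construction}

\subsection{A divergence-free tensor}

Fix $c=\frac18$ and
\[
G(t)=5t-\tfrac{10}3t^3+t^5,\qquad\text{so that}\qquad G'(t)=5(1-t^2)^2,\quad G(\pm1)=\pm\tfrac83 .
\]
For $x\in\R^3$ write $s=\jb x^{-1}$ and $p=sx$. Define
\begin{gather*}
M=(1-cp_3)I-c\,(p\otimes e+e\otimes p),\qquad T=s^4\big[(1-2cp_3)\,x\otimes x+M\big],\\
\Phi(w,z)=\jb w^{-6}G\big(z/\jb x\big).
\end{gather*}
Since $|p|\leq1$ we have $M\geq\frac12I$, hence $T\geq\frac12s^4I$.

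\begin{lem}\label{lem:div}
We have $\dv T=-5c\,s^7e$ and $\p_z\Phi=5s^7$. Therefore the tensor
\begin{equation}\label{eq:S}
S=T+\big(\jb w^{-4}+c\,\Phi\big)\,e\otimes e
\end{equation}
is divergence-free on $\R^3$.
\end{lem}

\begin{proof}
Put $T_0=s^4(I+x\otimes x)$ and $T_1=s^5(x\otimes e+e\otimes x-zI)$. Then $T=T_0-c\,(2p_3T_0+T_1)$. Using $\nabla s=-s^3x$ and $s^2|x|^2=1-s^2$ we compute
\begin{align*}
\dv T_0&=-4s^6(1+|x|^2)x+4s^4x=0,\\
\dv(p_3T_0)&=T_0(se-zs^3x)=s^5e,\\
\dv T_1&=\big(-s^5e+5s^7e-5s^7zx\big)-\big(s^5e-5s^7zx\big)=(5s^7-2s^5)e .
\end{align*}
This gives the first identity. The second follows from $1-p_3^2=s^2\jb w^2$ and $\p_zp_3=s^3\jb w^2$.
\end{proof}

\subsection{The metric}

Let $\Nc_0=S^3\times S^2$. We denote its points by $(p,s,\zeta)$, with $(p,s)\in\R^3\times\R$ of unit length and $\zeta\in\C\cup\{\infty\}$. Put $m=\jb\zeta^{-2}$. Then $m^2|d\zeta|^2$ is a round metric on $S^2$, with area form $\alpha=m^2d\zeta_1\wedge d\zeta_2$. The map that we want to calibrate is
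\[
U_0(x)=\Big(\frac{x}{\jb x},\frac1{\jb x},w\Big).
\]

On the hemisphere $\{s>0\}$ we use the coordinates $X=(W,Z)=p/s$, in which the first component of $U_0$ is the identity. The forms
\[
\sigma=s\,dp-p\,ds,\qquad\varpi=\sum_bp_b\,dp_{b+1}\wedge dp_{b+2}
\]
satisfy $\sigma=s^2dX$ and $\varpi=s^3\sum_bX_b\,dX_{b+1}\wedge dX_{b+2}$, while $p\times dp=s^2X\times dX$. Hence, for the tensor $T=T(X)$ above,
\begin{align*}
h^T&=(1-2cp_3)|p\times dp|^2+(\tr M)|\sigma|^2-M(\sigma,\sigma),\\
\om_a^T&=(1-2cp_3)\,p_a\varpi+\sum_bM_{ab}\,\sigma_{b+1}\wedge\sigma_{b+2}.
\end{align*}
These expressions are polynomial. They define $h^T$ and $\om^T$ on all of $S^3$, and they are invariant under $s\mapsto-s$. Since $|p\times dp|^2+|\sigma|^2$ is the round metric, $h^T$ is positive definite. Next put
\[
F_1=m\,G(p_3)-\tfrac12p_3G'(p_3)\big(s^2-m(1-p_3^2)\big),\qquad F=1+cF_1 .
\]
We have $|F_1|\leq\frac83+1$, so $F>\frac12$. Define on $\Nc_0$
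\[
h_0=h^T+F\,m^2|d\zeta|^2,\qquad\om^0=\big(\om_1^T,\ \om_2^T,\ \om_3^T+F\alpha\big).
\]
The metric $h_0$ is real analytic. Both $h_0$ and $\om^0$ are invariant under the involution $\iota(p,s,\zeta)=(p,-s,-\zeta)$. We apply Lemma \ref{lem:algebra} with $\mu=\frac12s^4$ on the first factor and (\ref{eq:Wirtinger}) on the second, and find
\begin{equation}\label{eq:coercive}
D_{h_0,\om^0}(A)\geq\tfrac14\big(\sigma_3(A_1)^2+\sigma_3(A_2)^2\big),\qquad D_{h_0,\om^0}(dU_0)=0 .
\end{equation}
The inequality holds for $s>0$, and then everywhere by symmetry and continuity. On the image of $U_0$ we have $s^2=m(1-p_3^2)$. Therefore $S(U_0^*h_0)$ is the tensor (\ref{eq:S}).

By Lemma \ref{lem:div} the forms $\om^0_1$ and $\om^0_2$ are closed. The form $\om_3^0$ is not, and we must correct it by an amount that (\ref{eq:coercive}) can absorb.

\subsection{Closing the third form}

Write $p'=p_1+ip_2$ and
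\[
\Xi=\sqrt m\,|p'-s\zeta| .
\]
If $\zeta=\zeta''/\zeta'$ with $|\zeta'|^2+|\zeta''|^2=1$, then $\Xi=|p'\zeta'-s\zeta''|$. So $\Xi$ is Lipschitz on $\Nc_0$ and $\Xi^2$ is real analytic. It is invariant under $\iota$ and vanishes on the image of $U_0$. Unless we say otherwise, the size of a form is measured with $h_0$.

\begin{Prop}\label{Prop:closing}
For small $\delta>0$ there is a continuous closed $2$-form $\om_3$ on $\{\Xi<2\delta\}$ such that, at every point,
\begin{equation}\label{eq:error}
\om_3-\om_3^0=\sigma_3\wedge O(\Xi)+O(\Xi^2).
\end{equation}
\end{Prop}

\begin{proof}
We construct one form where $\Xi$ is small compared with $|s|$, another where $\Xi$ and $s$ are both small, and then glue the two.

\medskip
\textbf{Step 1: the inner form}. On $\{s>0,\ \zeta\neq\infty\}$ we use the coordinates $y=(W,Z,\zeta)\in\R^5$. There $\Xi=s|\zeta-W|/\jb\zeta$. Consider the maps into $\R^3$
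\[
r_t=(W_t,Z),\qquad W_t=W+t(\zeta-W),\qquad t\in[0,1],
\]
and the $3$-form $\nu=5\jb x^{-7}dx_1\wedge dx_2\wedge dx_3$. By Lemma \ref{lem:div}, $\nu=d(\Phi\,dx_1\wedge dx_2)$ and $d\om_3^T=-c\,r_0^*\nu$. The homotopy formula gives $r_1^*\nu-r_0^*\nu=d\Lambda$, with
\[
\Lambda=\Big(\int_0^15\jb{r_t}^{-7}\,\mathrm{Im}\big(\overline{(\zeta-W)}\,dW_t\big)\,dt\Big)\wedge dZ .
\]
Thus $\Om=\Phi(\zeta,Z)\,d\zeta_1\wedge d\zeta_2-\Lambda$ satisfies $d\Om=r_0^*\nu$, and
\[
\om^{\rm in}=\om_3^T+\alpha+c\,\Om\qquad\text{is closed.}
\]

We estimate it on $\mathcal C=\{s>0,\ \Xi<s/8\}$. On this set $\zeta\neq\infty$ and $|\zeta-W|<\jb\zeta/8$, which implies $|\zeta-W|<\jb W/7$. Hence $\jb\zeta\leq C/s$, and $s\jb{r_t}$ is bounded above and away from zero. The differentials of the coordinates satisfy
\begin{equation}\label{eq:dy}
|dy|\leq Cs^{-2}\qquad\text{on }\mathcal C .
\end{equation}
Since $dZ=s^{-2}\sigma_3$ and $|\zeta-W|\leq C\Xi s^{-2}$, we obtain $\Lambda=\sigma_3\wedge O(s\,\Xi)$. Next define $\eta$ by $1+\eta=s^2\jb{r_1}^2$. Then
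\[
\Phi(\zeta,Z)\,d\zeta_1\wedge d\zeta_2=m\,G\big(p_3(1+\eta)^{-1/2}\big)\,\alpha,\qquad m\eta=s^2-m(1-p_3^2).
\]
Moreover $|\eta|=s^2\big||\zeta|^2-|W|^2\big|\leq Cs\,\Xi\jb\zeta^2\leq C\,\Xi\jb\zeta$, so $m\eta^2\leq C\Xi^2$. Taylor's formula in $\eta$ now gives $m\,G(p_3(1+\eta)^{-1/2})=F_1+O(\Xi^2)$; this is the reason for the definition of $F_1$. We have shown that $\om^{\rm in}$ satisfies (\ref{eq:error}) on $\mathcal C$.

\medskip
\textbf{Step 2: the outer form}. Let $\mathcal O=\{\Xi<2\delta,\ |s|<40\delta\}$. From $\sqrt m\,|p'|\leq\Xi+|s|$ we get
\begin{equation}\label{eq:small}
m(1-p_3^2)=m|p'|^2+ms^2\leq3(\Xi^2+s^2).
\end{equation}
So, for small $\delta$, the point $\zeta$ is close to $\infty$ on $\mathcal O\cap\{|p_3|\leq\frac12\}$. Let $\theta=\arg\zeta$. The form $m^2d\theta$ is smooth on $S^2\setminus\{0\}$, it is $O(m)$ near $\infty$, and $d(m^2d\theta)=-4m\alpha$. Choose a smooth function $G_0=G_0(p_3)$ equal to $\pm\frac83$ for $\pm p_3\geq\frac12$, and put
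\[
\Om_1=G_0\,m\,\alpha-\tfrac14m^2\,dG_0\wedge d\theta,\qquad
\Om_2=-\Big(\int_0^s5t^3\sqrt{1-t^2}\,dt\Big)\frac{\varpi}{|p|^3}.
\]
Both forms are smooth on $\mathcal O$ and invariant under $\iota$. The first is closed, because it equals $-\frac14d(G_0m^2d\theta)$ for $\zeta\neq0$. For $s>0$ the second is the solid angle form of $X$ multiplied by $-\int_{|X|}^\infty5r^2\jb r^{-7}dr$, so $d\Om_2=r_0^*\nu$. Therefore
\[
\om^{\rm out}=\om_3^T+\alpha+c\,(\Om_1+\Om_2)
\]
is closed for $s>0$, and by symmetry on all of $\mathcal O$. Since $|G-G_0|\leq C(1-p_3^2)$, estimate (\ref{eq:small}) gives
\begin{equation}\label{eq:outer}
\om^{\rm out}-\om_3^0=O(\Xi^2+s^2)\qquad\text{on }\mathcal O .
\end{equation}

\medskip
\textbf{Step 3: gluing}. Consider in $\R^5$ the truncated cone
\[
\mathcal K=\{|X|>1,\ |\zeta-W|<|X|/4\}.
\]
It contains $\mathcal C\cap\mathcal O$. On $\mathcal K\cap\{|p_3|\leq\frac12\}$ we have $|W|^2\geq|X|^2/2$, hence $|\zeta|\geq|X|/4$. The formulas above thus define a smooth closed form $\Psi=\Om-\Om_1-\Om_2$ on the whole of $\mathcal K$.

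We claim that, in the Euclidean coordinates $y$, the derivatives of order $k\geq0$ of the coefficients of $\Psi$ are $O(|y|^{-6-k})$. For $\Lambda$ and $\Om_2$ this is clear from their expressions. What remains of $\Psi$ is
\[
\jb\zeta^{-6}\big(G(\hat p)-G_0(p_3)\big)\,d\zeta_1\wedge d\zeta_2+\tfrac14m^2\,dG_0\wedge d\theta,\qquad\hat p=Z/\jb{r_1}.
\]
Where $|p_3|\leq\frac12$ the claim holds because $|\zeta|$ is comparable to $|y|$. Where $\pm p_3\geq\frac12$ the second term vanishes, $\pm\hat p>0$, and $G(\hat p)\mp\frac83$ is $(1\mp\hat p)^3$ times a polynomial in $\hat p$. The claim then follows from
\[
\jb\zeta^{-6}(1\mp\hat p)^3=\jb{r_1}^{-6}(1\pm\hat p)^{-3}.
\]

Integrating along rays from infinity we obtain a smooth primitive of $\Psi$ on $\mathcal K$,
\[
\beta_y=-\int_1^\infty t\,\Psi_{ty}(y,\cdot)\,dt ,
\]
whose coefficients are $O(|y|^{-5})$. By (\ref{eq:dy}), in the metric $h_0$ we have
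\begin{equation}\label{eq:beta}
|\beta|\leq Cs^3,\qquad|d\beta|\leq Cs^2\qquad\text{on }\mathcal C\cap\mathcal O .
\end{equation}
The function $\chi_1=\chi(32\,\Xi/s)$ equals $1$ for $\Xi\leq s/16$, vanishes for $\Xi\geq3s/32$, and satisfies $|d\chi_1|\leq C/s$. On $\{\Xi<2\delta,\ s>0\}$ define
\[
\om_3=\om^{\rm in}\ \text{ where }\Xi<s/16,\qquad\quad\om_3=\om^{\rm out}+c\,d(\chi_1\beta)\ \text{ on }\mathcal O .
\]
The two regions cover this set, and the definitions agree on their intersection. We extend $\om_3$ to $\{s<0\}$ by means of $\iota$, and we set $\om_3=\om^{\rm out}$ on $\{s=0\}$.

By (\ref{eq:beta}) we have $d(\chi_1\beta)=O(s^2)$, so $\om_3$ is continuous. If we multiply $\chi_1\beta$ by $1-\chi(s/\epsilon)$, we obtain a smooth closed form that differs from $\om_3$ by $O(\epsilon^2)$. So $\om_3$ is closed. Finally (\ref{eq:error}) follows from Step 1 where $\Xi<|s|/16$, and from (\ref{eq:outer}) and (\ref{eq:beta}) where $|s|\leq16\,\Xi$.
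\end{proof}

\section{Blow up analysis - proof of Theorem \ref{thm:analytic}}

\textbf{The target}. Let $\om=(\om_1^T,\om_2^T,\om_3)$, let $L>0$, and abbreviate $\varsigma^2=\sigma_3(A_1)^2+\sigma_3(A_2)^2$. The form $\om_3$ enters $D$ only through $\om_3(A_1,A_2)$. So (\ref{eq:coercive}) and (\ref{eq:error}) give, on $\{\Xi<2\delta\}$,
\[
D_{(1+L\Xi^2)h_0,\,\om}(A)\geq\tfrac14\varsigma^2+\tfrac L2\,\Xi^2|A|^2-C\,\Xi|A|\,\varsigma-C\,\Xi^2|A|^2 .
\]
We fix $L$ so large that the right hand side is non-negative. For $A=dU_0$ the left hand side vanishes, because $\Xi\circ U_0=0$.

By Sard's theorem we may choose $\delta$ so that $\delta^2$ is a regular value of $\Xi^2$. Then
\[
\Nc=\{(y,t)\in\Nc_0\times\R:\ \Xi(y)^2+t^2=\delta^2\}
\]
is a closed real analytic $5$-manifold. Let $h$ be the restriction to $\Nc$ of the analytic metric $(1+L\Xi^2)h_0+dt^2$. The pull-back of $\om$ is a calibrating triple on $(\Nc,h)$, and the map
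\[
U=(U_0,\delta):\R^3\to\Nc
\]
is calibrated. So are its dilations $u_\ell$, since $D$ is quadratic. Proposition \ref{Prop:calibrated} shows that these maps are harmonic and gives (i).

\medskip
\textbf{The limit}. We have $U^*h=U_0^*h_0$. Hence $S_{u_\ell}(x)=\ell^2S(\ell x)$, with $S$ as in (\ref{eq:S}), and $\frac12|du_\ell|^2=\tr S_{u_\ell}$ by (\ref{eq:inverse}). Away from the axis $\{w=0\}$ the maps $u_\ell$ converge smoothly to
\[
u(x)=\Big(\frac x{|x|},\,0,\,\infty,\,\delta\Big).
\]
On the sphere $\{s=0\}$ the metric $h^T$ restricts to $(1-2cp_3)|dp|^2$. Therefore
\[
S_u=\Big(1-2c\frac{z}{|x|}\Big)\frac{x\otimes x}{|x|^4}.
\]
The tensors $\ell^2T(\ell x)$ are bounded by $C|x|^{-2}$ and converge to $S_u$ for $x\neq0$, hence in $L^1(B^3)$. The coefficient of $e\otimes e$ in (\ref{eq:S}) is bounded by $C\jb w^{-4}$ and tends to $\jb w^{-4}\pm\frac83c\jb w^{-6}$ as $z\to\pm\infty$. Since $\int_\C\jb w^{-4}=\pi$ and $\int_\C\jb w^{-6}=\frac\pi2$, its dilations converge as measures to $\Theta\,\Hc^1$ on the axis, where
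\[
\Theta=\Theta_\pm=\pi\pm\frac{4\pi c}3=\pi\pm\frac\pi6\qquad\text{for }\pm z>0 .
\]
This proves the energy bound and (ii). Finally, for $Y\in C^\infty_c(B^3,\R^3)$, polar coordinates give
\[
\int S_u:\nabla Y=\int_{S^2}(1-2cp_3)\int_0^\infty p\cdot\p_rY(rp)\,dr\,d\Hc^2(p)=\frac{8\pi c}3\,Y_3(0)=\frac\pi3\,Y_3(0).
\]
This is (iii).\qed

\begin{oss}
The bubbles are the spheres $S_\pm=\{p=\pm e,\ s=0,\ t=\delta\}$, and $\om_3$ has periods $\Theta_\pm$ on them. The null-homologous cycles $u_\ell(\p B^3)$ converge to $u(\p B^3)+S_+-S_-$. Hence the period of $\om_3$ on $u(\p B^3)$ is $\Theta_--\Theta_+$, which by (\ref{eq:rows}) is once more (iii). In the homological argument of \cite{BT} the corresponding term is absent, because $u$ is smooth inside the sphere.
\end{oss}

\begin{oss}
Near the image of $U$ the manifold $\Nc$ is a graph over $\Nc_0$, and $h-h_0=O(\Xi^2)$. So $U_0$ is harmonic into $(S^3\times S^2,h_0)$, and its dilations satisfy (ii) and (iii) with this fully explicit target. We pass to $\Nc$ in order to have (i): in $S^3\times S^2$ the two bubbles are homologous, so $\om_3$ cannot extend as a closed form.
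\end{oss}

\section{Prescribed blow-up sets - proof of Theorem \ref{thm:cantor}}

Our maps will have the form $x\mapsto(x,v(x))$, where on each horizontal plane $v$ is close to the bubble $\lambda(z)/w$. As before we first produce a divergence-free stress-energy tensor and afterwards the metric. Until Step 5 we work on the ball $B_2$ of radius $2$.

\medskip
\textbf{The size of the bubble}. Choose a smooth $\varphi:\R\to[0,1]$ that is positive outside $K$ and vanishes to infinite order on $K$. We require that, on each component of $\R\setminus K$, it be a non-decreasing function of the distance to $K$. A sum of bump functions with rapidly decreasing heights will do. For a parameter $\epsilon=(\epsilon_1,\epsilon_2)\in[-1,1]^2$ put
\[
\lambda(z,\epsilon)=\exp\Big(-\frac1{\epsilon_1^2\varphi(z)+\epsilon_2^2}\Big),\qquad\xi=\frac w\lambda,\qquad\rho=|w|^2 ,
\]
with $\lambda=0$ where the denominator vanishes. A prime denotes a derivative in $z$.

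For $k\in\R$ let $\Sc^k$ be the class of smooth functions of $(z,\epsilon)$ on $\{\lambda>0\}$ whose derivatives of every order, including order zero, are $O(\lambda^{k-\eta})$ for every $\eta>0$. We allow a further variable, $\xi$ or $\rho$, in a compact set. We will use the following facts.
\begin{description}
\item[(a)] $\lambda^k\in\Sc^k$, $\log\lambda\in\Sc^0$ and $\Sc^k\Sc^l\subset\Sc^{k+l}$.
\item[(b)] For $k>0$, an element of $\Sc^k$ extends by zero to a smooth function across $\{\lambda=0\}$. It tends to zero with all derivatives as $\epsilon\to0$.
\item[(c)] On functions of $(\xi,z,\epsilon)$, the operator $\nabla_w=\lambda^{-1}\nabla_\xi$ maps $\Sc^k$ to $\Sc^{k-1}$. The derivative in $z$ at fixed $w$, which we denote by $\p_z$, differs from the one at fixed $\xi$ by $-(\lambda'/\lambda)\,\xi\cdot\nabla_\xi$. So it preserves $\Sc^k$.
\end{description}

\textbf{Step 1: the tail}. Let $\kappa=\kappa(z,\epsilon)\in\Sc^1$ be a real function, to be chosen in Step 2. Define $P_j,Q_j\in\Sc^1$ by $P_0=-\lambda''/4$, $Q_0=\kappa$ and, for $j\geq1$,
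\[
4j(j+1)P_j=-P_{j-1}'',\qquad4j(j+1)Q_j=-Q_{j-1}''-4(2j+1)P_j .
\]
The class $\Sc^1$ is defined by countably many seminorms. As in Borel's lemma, we can therefore choose constants $\delta_j\downarrow0$ so that
\[
P=P_0+\sum_{j\geq1}\chi(\rho/\delta_j)\rho^jP_j,\qquad Q=Q_0+\sum_{j\geq1}\chi(\rho/\delta_j)\rho^jQ_j
\]
satisfy $P-P_0,\ Q-Q_0\in\rho\,\Sc^1$ as functions of $(\rho,z,\epsilon)$. For $w\neq0$ put
\[
b=\frac\lambda w+\bar w\,(P\log\rho+Q),\qquad f=\Delta b .
\]
For a function $\phi(\rho)$ we have $\Delta_w(\bar w\phi)=4\bar w(\rho\phi_{\rho\rho}+2\phi_\rho)$. The recursion says precisely that all terms in the expansion of $f$ at $\rho=0$ cancel. Hence $f$, and also the vector field $f\cdot\nabla b$, extend to smooth functions of $(x,\epsilon)$ that vanish to infinite order on the axis. As functions of $(\xi,z,\epsilon)$ they belong to every $\Sc^k$.

\medskip
\textbf{Step 2: the core}. Fix a rotationally symmetric conformal metric $g$ on $S^2=\C\cup\{\infty\}$ that equals $|d\zeta|^2$ for $|\zeta|\leq1$. Define a map into $S^2$ by
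\[
v=\frac\lambda w+\big(1-\chi(|\xi|)\big)\Big(b-\frac\lambda w\Big),
\]
where $\chi(|\xi|)=0$ if $\lambda=0$. It is smooth in $(x,\epsilon)$ outside $\{w=0,\ \lambda=0\}$. From now on $\epsilon$ is small, so that $|v-\lambda/w|\leq\frac1{100}$. In particular $v$ takes values in the flat part of $g$ for $|\xi|\geq2$. For $|\xi|\leq5$,
\begin{equation}\label{eq:v}
v=\frac1\xi+(1-\chi)\,\lambda\,\bar\xi\,\big(P_0\log(\lambda^2|\xi|^2)+\kappa\big)+\Sc^4 .
\end{equation}
The last two terms lie in $\Sc^2$ and vanish for $|\xi|\leq2$. The map $\lambda/w$ is holomorphic in $w$, so only derivatives in $z$ contribute to its tension field, which is thus in $\Sc^0$ (near $\xi=0$ we take components in the chart $1/\zeta$). It follows that
\[
\tau(v)=\tau_0+\frac\kappa\lambda\,\Delta_\xi\big((1-\chi)\bar\xi\big)+\Sc^2 ,
\]
where
\[
\tau_0=\tau(\lambda/w)+\frac{P_0}\lambda\,\Delta_\xi\big((1-\chi)\bar\xi\log(\lambda^2|\xi|^2)\big)\in\Sc^0
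\]
depends only on $\xi,\lambda,\lambda',\lambda''$. Consider the vector field
\[
E=(E_w,E_z)=\dv S(v^*g)+f\cdot\nabla b=-g(\tau(v),\nabla v)+f\cdot\nabla b .
\]
It vanishes for $|\xi|\geq3$, and $E_w\in\Sc^{-1}$, $E_z\in\Sc^0$. The construction is equivariant under rotations and reflections of $w$. So $E_z$ is a radial function and $E_w$ is a radial vector field on each horizontal plane.

By (\ref{eq:v}), $w\cdot\nabla_wv=-1/\xi+\Sc^2$. Write $1-\chi(|\xi|)=\phi(|\xi|^2)$. Then
\[
\int_\C\Delta_\xi(\phi\,\bar\xi)\cdot\frac1\xi\,d\xi=4\pi\int_0^\infty(t\phi_{tt}+2\phi_t)\,dt=4\pi .
\]
Consequently $\int w\cdot E_w\,dw=J+4\pi\lambda\kappa+\Sc^4$, where
\[
J=-\lambda^2\int_{|\xi|\leq3}g\big(\tau_0,\,\xi\cdot\nabla_\xi(1/\xi)\big)\,d\xi\in\Sc^2
\]
does not depend on $\kappa$. We choose $\kappa=-J/(4\pi\lambda)\in\Sc^1$, and obtain
\begin{equation}\label{eq:balance}
\int w\cdot E_w\,dw\in\Sc^4 .
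\end{equation}

We also need to control $\mathcal I=\int E_z\,dw\in\Sc^2$.

\medskip
\textbf{Claim}: $\mathcal I=\mathcal J'$ for some $\mathcal J\in\Sc^2$.
\medskip

The function $\kappa$ depends only on $\lambda,\lambda',\lambda''$. It is even in $\lambda'$ and vanishes when $\lambda'=\lambda''=0$. At a point $z\in K$ all derivatives of $\lambda$ in $z$ vanish. So $P_j$ and $Q_j$ vanish there to infinite order in $z$, and
\begin{equation}\label{eq:onK}
v=\lambda/w,\qquad\p_zv=0,\qquad\mathcal I=0\qquad\text{for }z\in K .
\end{equation}
On a bounded component of $\R\setminus K$ the function $\lambda$ is even about the midpoint. Then so are $b$ and $v$, and $\mathcal I$ is odd. Let $\mathcal J$ be the primitive of $\mathcal I$ that vanishes at one point of $K$. By what we have just seen it vanishes on all of $K$, so $\mathcal J(z)$ is the integral of $\mathcal I$ from a nearest point of $K$. On this interval $\lambda\leq\lambda(z)$. This gives the required bounds for $\mathcal J$ and its derivatives in $\epsilon$. The remaining derivatives are derivatives of $\mathcal I$, and the claim is proved.

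\medskip
\textbf{Step 3: correcting the stress-energy tensor}. All objects in this step are supported in $\{|\xi|\leq3\}$. Fix a smooth radial function $\psi(\xi)$ with this support and $\int\psi\,d\xi=1$. Put
\[
N=-\mathcal J\lambda^{-2}\psi\in\Sc^0 .
\]
Then $E_z+\p_zN$ has integral zero on each horizontal plane. Viewing it as a function of $\rho$, we set
\[
V=-\Big(\frac1{2\rho}\int_0^\rho(E_z+\p_zN)\Big)w\in\Sc^1,\qquad\text{so that}\qquad\dv_wV=-E_z-\p_zN .
\]
By (\ref{eq:balance}), and because $\int w\cdot\p_zV\,dw\in\Sc^4$,
\[
\Pi=\tfrac12\lambda^{-2}\psi\int w\cdot(E_w+\p_zV)\,dw\ \in\Sc^2 .
\]
The radial field $E_w+\p_zV+\nabla_w\Pi$ lies in $\Sc^{-1}$; write it as $R(\rho)\,w$. By the choice of $\Pi$ its product with $w$ has integral zero, that is, $\int_0^\infty tR(t)\,dt=0$. Hence the trace-free $2\times2$ matrix
\[
\Gamma=-\Big(\frac1{2\rho^2}\int_0^\rho tR(t)\,dt\Big)\big(2\,w\otimes w-\rho I_2\big)\in\Sc^0
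\]
is supported in $\{|\xi|\leq3\}$, and $\dv_w\Gamma=-Rw$. Altogether
\[
\dv\begin{pmatrix}\Gamma+\Pi I_2&V\\V^{t}&N\end{pmatrix}=-E .
\]
By (\ref{eq:inverse}) this matrix is $S(\gamma)$ for
\[
\gamma=(\Pi+N)|dw|^2-\Gamma(dw,dw)-2(V\cdot dw)\,dz+2\Pi\,dz^2 .
\]
Since $dw=\lambda\,d\xi+\lambda'\xi\,dz$, \textit{all coefficients of $\gamma$ in the coordinates $(\xi,z)$ belong to $\Sc^2$}. They therefore extend smoothly across $\{\lambda=0\}$. It is for the coefficient of $dz^2$ that we needed (\ref{eq:balance}).

\medskip
\textbf{Step 4: the metric}. On $B_2\times S^2$ we use coordinates $(X,\zeta)$, with $X=(W,Z)$. By (\ref{eq:v}), the map $\xi\mapsto v(\lambda\xi,Z)$ on $\{|\xi|\leq5\}$ is a small perturbation of $1/\xi$. It depends smoothly on $(Z,\epsilon)$, also across $\{\lambda=0\}$. Let $\xi(\zeta,Z)$ be its inverse. Pull $\gamma$ back by $(X,\zeta)\mapsto(\xi(\zeta,Z),Z)$ and extend it by zero; call the result $\hat\gamma$. Define a symmetric tensor $H$ on $B_2$ by requiring $S(H)$ to be diagonal, with entries
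\[
S(H)_{aa}=\frac12+\int_0^{x_a}f\cdot\p_ab\;dx_a .
\]
Then $\dv S(H)=f\cdot\nabla b$. The tensor $h'_\epsilon=H+g+\hat\gamma$ is smooth in all variables and tends to $|dX|^2+g$ as $\epsilon\to0$. So it is a Riemannian metric for small $\epsilon$.

Let $u_\epsilon(x)=(x,v(x))$. We have $|v|\leq0.21$ for $|w|\geq5\lambda$ and $|v|\geq0.24$ for $|w|\leq4\lambda$. Hence the points of the graph at which $|\xi(\zeta,Z)|\leq4$ are exactly those with $|w|\leq4\lambda$, and there $\xi(\zeta,Z)=w/\lambda$. It follows that $u_\epsilon^*h'_\epsilon=H+v^*g+\gamma$, and Step 3 gives
\[
\dv S(u_\epsilon^*h'_\epsilon)=E-E=0 .
\]
By (\ref{eq:BE}), the covector $\tau^\flat=h'_\epsilon(\tau(u_\epsilon),\cdot)$ is conormal to the graph.

We remove this normal part by a conformal change. If a function $q$ vanishes on the graph, the tension field of $u_\epsilon$ for the metric $e^qh'_\epsilon$ is $\tau(u_\epsilon)-\frac12|du_\epsilon|^2\nabla q$. So we need a function $q$, smooth in $(X,\zeta,\epsilon)$, with
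\begin{equation}\label{eq:q}
q=0\quad\text{and}\quad dq=2|du_\epsilon|^{-2}\tau^\flat\qquad\text{along the graph.}
\end{equation}

For $|\xi|<5$ the graph has the equation $W=\lambda(Z)\,\xi(\zeta,Z)$. Thus $\tau^\flat=\tau_W\cdot d(W-\lambda\xi)$, where $\tau_W$ is the $dW$-component of $\tau^\flat$. In the coordinates $(\xi,z)$ the map $u_\epsilon$ and the operators $\lambda\nabla$ and $\lambda^2\Delta$ extend smoothly across $\{\lambda=0\}$. Hence $\lambda^2\tau_W$ and $\lambda^2|du_\epsilon|^2$ are smooth functions of $(\xi,z,\epsilon)$, and the latter is positive. Evaluating them at $(\xi(\zeta,Z),Z)$, we obtain the smooth function
\[
q_1=2\chi(|\xi|-1)\,\frac{\lambda^2\tau_W}{\lambda^2|du_\epsilon|^2}\cdot(W-\lambda\xi),
\]
which we extend by zero.

For $|W|>3\lambda$ the graph has the equation $\zeta=b(X)$, and near it $h'_\epsilon=H+|d\zeta|^2$. Thus $\tau^\flat=f\cdot d(\zeta-b(X))$. Let $\tilde\zeta:S^2\to\C$ be a smooth function equal to $\zeta$ for $|\zeta|\leq1$, and put
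\[
q_2=2\Big(1-\chi\big(|W|/\lambda-1\big)\Big)\frac{f(X)\cdot\big(\tilde\zeta-b(X)\big)}{\tr H(X)+|\nabla b(X)|^2}.
\]
This is smooth for $W\neq0$. Each derivative of each factor is bounded by a negative power of $|W|$, while $f$ vanishes to infinite order at $W=0$. So $q_2$ is smooth everywhere.

On the graph the two cut-off functions add up to $1$, so $q=q_1+q_2$ satisfies (\ref{eq:q}). We have obtained a smooth family of metrics $h_\epsilon=e^qh'_\epsilon$ such that, whenever $\epsilon_2\neq0$, the map $u_\epsilon$ is smooth and harmonic for $h_\epsilon$.

\medskip
\textbf{Step 5: a single target}. Embed $B_2$ in a torus $\mathbb T^3$. Interpolating with a fixed metric outside $B_{3/2}\times S^2$, we may regard $h_\epsilon$ as a smooth family of metrics on $\mathbb T^3\times S^2$. Fix a small $\epsilon_1>0$. Choose a small smooth function $\vartheta$ on $S^1=\R/\mathbb Z$ with $\vartheta(0)=0$, having critical points $t_\ell\to0$ at which $\vartheta(t_\ell)\neq0$. Give $\Nc=\mathbb T^3\times S^2\times S^1$ the metric
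\[
h=h_{(\epsilon_1,\vartheta(t))}+dt^2 .
\]
The slices $\{t=t_\ell\}$ are totally geodesic. Therefore $u_\ell=\big(u_{(\epsilon_1,\vartheta(t_\ell))},t_\ell\big)$ is a smooth harmonic map from $B^3$ into $(\Nc,h)$. Outside $K$ these maps converge smoothly to $u=(u_{(\epsilon_1,0)},0)$.

We have $|du_\ell|^2=\tr H+|dv|_g^2+\tr\gamma$. The integral of this function over a horizontal slice of $B^3$ is bounded independently of $z$ and $\ell$. Indeed, on $\{|\xi|\leq3\}$ it is bounded by (\ref{eq:v}) and because $\tr\gamma\in\Sc^0$. On the rest of the slice the formula for $b$ bounds it by $C(1+\lambda'^2|\log\lambda|)\leq C$. So the energies are bounded.

For $z\notin K$ the energy densities converge uniformly on the slice. For $z\in K$ we use (\ref{eq:onK}) and $\lambda\to0$: on the slice, $\frac12|dv|_g^2$ converges to $\Theta\,\delta_0$, where $\Theta$ is the area of $(S^2,g)$, and $\tr\gamma\to0$ in $L^1$. By dominated convergence in $z$,
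\[
\tfrac12|du_\ell|^2dx\rightharpoonup\tfrac12|du|^2dx+\Theta\,\Hc^1|_K .
\]
Since $|du_\ell|\to\infty$ at every point of $K$, we have $\Sigma=K$.

It remains to find $\Sing u$. For $\epsilon_2=0$ we have $v(w,z)=0$ when $z\in K$ and $w\neq0$. So $u$ is smooth near the interior points of $K$. On the other hand $v(0,z)=\infty$ when $z\notin K$. Every neighbourhood of a boundary point of $K$ thus contains regular points where $v=0$ and regular points where $v=\infty$, and $u$ is not continuous there. Hence $\Sing u$ is the boundary of $K$.\qed

\section{An application to the heat flow}

The Question has a parabolic version. For a sequence of smooth harmonic map flows with bounded energies, the limit map and the defect measure together satisfy an inequality of Brakke type. The defect measure by itself moves by mean curvature when the limit map satisfies suitable stationarity and energy conditions; see \cite{LiTianFlow} and \cite{LinWang}. Our examples show that some condition of this kind is needed.

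\begin{cor}
For every $n\geq3$ there are smooth solutions $u_\ell:B^n\times\R\to\Nc$ of the harmonic map flow, with uniformly bounded energies and with a closed real analytic target, whose defect measures do not form a Brakke flow.
\end{cor}

\begin{proof}
Take the maps of Theorem \ref{thm:analytic}, constant in time and in $x_4,\dots,x_n$. At every time the first variation of the defect varifold is
\[
Y\longmapsto-\frac\pi3\int_{\{x_1=x_2=x_3=0\}}Y_3\,d\Hc^{n-3}.
\]
It is non-zero and singular with respect to $\Theta\,\Hc^{n-2}|_\Sigma$. For a Brakke flow, the first variation is absolutely continuous with respect to the weight measure at almost every time.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BE} P. Baird, J. Eells, \textit{A conservation law for harmonic maps}, Geometry Symposium (Utrecht, 1980), Lecture Notes in Math. 894, Springer, 1981.
\bibitem{BT} C. Bellettini, G. Tian, \textit{Compactness results for triholomorphic maps}, J. Eur. Math. Soc. 21 (2019); arXiv:1507.06558.
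\bibitem{Beth} F. Bethuel, \textit{On the singular set of stationary harmonic maps}, Manuscripta Math. 78 (1993).
\bibitem{BC} H. Brezis, J.-M. Coron, \textit{Large solutions for harmonic maps in two dimensions}, Comm. Math. Phys. 92 (1983).
\bibitem{ChenLi} J. Chen, J. Li, \textit{Quaternionic maps between hyperk\"ahler manifolds}, J. Differential Geom. 55 (2000).
\bibitem{CH} J.-M. Coron, F. H\'elein, \textit{Harmonic diffeomorphisms, minimizing harmonic maps and rotational symmetry}, Compositio Math. 69 (1989).
\bibitem{DLL} W. Ding, J. Li, W. Li, \textit{Nonstationary weak limit of a stationary harmonic map sequence}, Comm. Pure Appl. Math. 56 (2003).
\bibitem{Evans} L. C. Evans, \textit{Partial regularity for stationary harmonic maps into spheres}, Arch. Rational Mech. Anal. 116 (1991).
\bibitem{HLP} R. Hardt, F.-H. Lin, C.-C. Poon, \textit{Axially symmetric harmonic maps minimizing a relaxed energy}, Comm. Pure Appl. Math. 45 (1992).
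\bibitem{Helein} F. H\'elein, \textit{Diff\'eomorphismes harmoniques entre un ouvert de $\R^3$ et une vari\'et\'e riemannienne}, C. R. Acad. Sci. Paris 308 (1989).
\bibitem{JLY} W. Jiang, C. Li, W. Yu, \textit{Prescribed singular sets for stationary harmonic maps}, arXiv:2609.21443.
\bibitem{LiTian} J. Li, G. Tian, \textit{A blow-up formula for stationary harmonic maps}, Internat. Math. Res. Notices (1998).
\bibitem{LiTianFlow} J. Li, G. Tian, \textit{The blow-up locus of heat flows for harmonic maps}, Acta Math. Sin. (Engl. Ser.) 16 (2000).
\bibitem{LW} S. Li, Z. Wang, \textit{A stationary harmonic map with a nonstationary tangent map}, arXiv:2610.17938.
\bibitem{Lin} F.-H. Lin, \textit{Gradient estimates and blow-up analysis for stationary harmonic maps}, Ann. of Math. 149 (1999).
\bibitem{LR} F.-H. Lin, T. Rivi\`ere, \textit{Energy quantization for harmonic maps}, Duke Math. J. 111 (2002).
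\bibitem{LinWang} F.-H. Lin, C. Y. Wang, \textit{Harmonic and quasi-harmonic spheres, III. Rectifiability of the parabolic defect measure and generalized varifold flows}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 19 (2002).
\bibitem{NV} A. Naber, D. Valtorta, \textit{Energy identity for stationary harmonic maps}, arXiv:2401.02242.
\bibitem{Schoen} R. Schoen, \textit{Analytic aspects of the harmonic map problem}, Seminar on Nonlinear Partial Differential Equations, MSRI Publ. 2, Springer, 1984.
\bibitem{Simon} L. Simon, \textit{Stable minimal hypersurfaces in $\R^{N+1+\ell}$ with singular set an arbitrary closed $K\subset\{0\}\times\R^\ell$}, Ann. of Math. 197 (2023).
\bibitem{White} B. White, \textit{Nonunique tangent maps at isolated singularities of harmonic maps}, Bull. Amer. Math. Soc. 26 (1992).
\end{thebibliography}
\end{document}
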